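\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\hh}{\widehat{\mathfrak h}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
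\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Superrigidity for $L^p$ measure equivalence of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a large class of nilpotent groups is rigid under $L^p$ measure equivalence (ME) for a finite $p$. If $H$ belongs to this class and has step $s$, then every compactly generated group which is $L^{4s^2}$ ME to $H$ has $H$ as its real Malcev completion. The class contains the deep nilpotent quotients of generic presentations with many relators, congruence kernels over local rings, and many complex groups.

To achieve this, we prove a cocycle superrigidity theorem: a sufficiently integrable cocycle with surjective mean is cohomologous to a homomorphism, modulo the last terms of the lower central series. The proof induces a non-central extension and uses the heat flow to find a finite dimensional subrepresentation of the induced module.

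As an application, we find nilpotent groups which are $L^\infty$ ME but not $L^{36}$ orbit equivalent. This answers a question of Delabie, Llosa Isenrich and Tessera.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This work is about how much of a nilpotent group can be recovered from a measure equivalence (ME) or an orbit equivalence (OE) whose cocycles have a finite $p$-th moment. For $p=1$ one recovers the asymptotic cone and nothing else. We show that for many groups a finite value of $p$ determines the whole Lie algebra, and most of the cocycle too. We begin with what is known. Our results are stated from Section \ref{intro:rigidity} on.

\subsection{The classification problem}

A compactly generated locally compact group of polynomial growth is quasi-isometric, and $L^\infty$ ME, to a simply connected nilpotent Lie group, its \emph{Losert--Malcev completion} (see \cite[Section 1.1]{DLT}). Austin \cite{Aus} showed that the associated Carnot group $\gr(G)$ is an invariant of $L^1$ ME. Delabie, Llosa Isenrich and Tessera \cite{DLT} proved that groups with the same Carnot group are in turn $L^p$ ME for some $p>1$. Write $p_{ME}(G,H)$ and $p_{OE}(G,H)$ for the suprema of the exponents for which $G$ and $H$ are $L^p$ ME, respectively $L^p$ OE. They asked the following.

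\begin{problem}[{\cite[Problems 1.10 and 10.1, Question 10.3]{DLT}}]\label{prob}
Let $G$ and $H$ be groups of polynomial growth.
\begin{enumerate}
\item Is $p_{ME}(G,H)$ finite when their completions are not isomorphic?
\item If they are $L^\infty$ ME, are they quasi-isometric?
\item Is $p_{ME}(G,H)=p_{OE}(G,H)$?
\end{enumerate}
\end{problem}

Their obstruction for finite $p$ is that the existence of a central extension of maximal step is preserved \cite[Theorem 1.13]{DLT}. This separates certain pairs, but does not classify.\footnote{The preprint \cite{Das} asserts that $L^1$ ME already determines the Malcev completion. This is incompatible with \cite[Theorem 1.4]{DLT}.}

More is known for quasi-isometries. They preserve the real cohomology algebra by work of Shalom \cite{Sha} and Sauer \cite{Sau}; see also \cite{AY}. Manin and Young \cite{MY} report that two recent AI-generated papers prove that quasi-isometric simply connected nilpotent Lie groups are isomorphic. We have not seen these papers and do not use their result. It does not by itself answer Problem \ref{prob}, since a coupling need not come from a quasi-isometry.

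\subsection{Rigidity at a finite exponent}\label{intro:rigidity}

We need two algebraic conditions. The first concerns the relations of low degree of the Carnot algebra. The second says that the group can be continued beyond its last step.

\begin{definition}\label{def}
Let $H$ be a simply connected nilpotent Lie group of step $s$, and let $w\geq2$ and $k\geq 1$. Let $L$ be the graded Lie algebra generated by $\gr_1\fh$ subject only to the relations of $\gr\fh$ of degree at most $w$.
\begin{enumerate}
\item $H$ is \emph{$w$-non-resonant} if the largest metabelian quotient $L/L''$ is finite dimensional, or if $\gr\fh$ is a complex graded Lie algebra.
\item $H$ is \emph{$k$-extendable} if $\fh=\hh/\gamma_{s+1}\hh$ for a nilpotent Lie algebra $\hh$ such that, for $1\leq j<k$, no non-zero element of $\gr_j\hh$ commutes with $\gr_{s+1}\hh$.
\item $H$ is \emph{deep} if (1) and (2) hold for some $w$ and $k$ with $s/3<k\leq s+1-w$.
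\end{enumerate}
\end{definition}

Condition (1) holds as soon as the largest metabelian quotient of $\gr\fh$ has step less than $w$. For $w=2$, finite dimensionality of $L/L''$ is the vanishing resonance condition of \cite{PS}. Our main result is the following.

\begin{theorem}\label{thm:ME}
Let $H$ be a deep group of step $s$ and let $G$ be a compactly generated, unimodular, locally compact second countable group. The following are equivalent.
\begin{enumerate}
\item $G$ and $H$ are $L^{4s^2}$ ME;
\item $G$ and $H$ are $L^\infty$ ME;
\item $G$ and $H$ are quasi-isometric;
\item $G$ has polynomial growth and its Losert--Malcev completion is isomorphic to $H$.
\end{enumerate}
\end{theorem}

This answers the first two parts of Problem \ref{prob} whenever one of the groups is deep, with an exponent independent of the dimension. We do not settle them for all nilpotent groups. For instance, filiform groups of step at least $3$ are not deep. The class is nevertheless large.

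\begin{proposition}\label{prop:examples}
The following groups of step $s$ are deep.
\begin{enumerate}
\item \emph{Generic presentations.} Let $\ff$ be the free Lie algebra on $m$ generators, and let $w\geq 2$, $s>\frac32(w-1)$ and
\[
2m-2\leq r\leq \max_{a+b=m-1}ab^{w-1}.
\]
Take $\fh=\ff/(\rho_1+\tau_1,\dots,\rho_r+\tau_r,\ff_{>s})$, where $\rho$ lies in a suitable non-empty Zariski open subset of $(\ff_w)^r$ and the $\tau_i\in\ff_{>w}$ are arbitrary.
\item \emph{Congruence kernels.} Take $\fh=\fs\otimes\fm/\fm^{s+1}$, where $s\geq5$, $\fs$ is semisimple, and $\fm$ is the maximal ideal of a Noetherian local $\R$-algebra with residue field $\R$ whose graded ring has a non-zero-divisor of degree one.
\item \emph{Complex groups.} Take the complexification of any $k$-extendable group with $s/3<k<s$.
\end{enumerate}
\end{proposition}

Taking $m$ and $w$ large in (1), we see that every simply connected nilpotent Lie group is a quotient of a deep one. By (2), Theorem \ref{thm:ME} applies to the Malcev completion of the kernel of $SL_n(\Z[t]/t^{s+1})\to SL_n(\Z)$. The exponent has to grow with the step: for each $s\geq3$ there is a deep non-Carnot group with $p_{ME}(H,\gr(H))\geq s/2$ (Remark \ref{rem:lower}).

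\subsection{Superrigidity of cocycles}

Let $G$ act on the right on a probability space $(X,\mu)$, preserving $\mu$. An \emph{$L^p$ cocycle} is a measurable map $\alpha\colon X\times G\to H$ with
\[
\alpha(x,gg')=\alpha(x,g)\alpha(xg,g')
\]
such that the word length $|\alpha(\cdot,g)|$ is in $L^p$ for every $g$. Its \emph{mean} is the homomorphism $G\to H/[H,H]$ obtained by projecting $\alpha$ and integrating over $X$. Theorem \ref{thm:ME} is deduced from the next result, which assumes no invertibility.

\begin{theorem}\label{thm:super}
Let $G$ and $H$ be simply connected nilpotent Lie groups. Assume that $H$ has step $s$ and is $k$-extendable, that $G$ has step at most $s$ and is $w$-non-resonant, and that $k\leq s+1-w$. Let $\alpha\colon X\times G\to H$ be an $L^{4s^2}$ cocycle over an ergodic action, with surjective mean.
\begin{enumerate}
\item There are a homomorphism $\overline\varphi\colon G\to H/\gamma_kH$ and a measurable map $b\colon X\to H$ such that, for every $g$ and almost every $x$,
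\[
b(x)^{-1}\alpha(x,g)\,b(xg)=\overline\varphi(g) \mod \gamma_kH.
\]
\item If $3k>s$, then $\overline\varphi$ lifts to a homomorphism $\varphi\colon G\to H$ whose projection to $H/[H,H]$ is the mean of $\alpha$. In particular, $\varphi$ is surjective.
\end{enumerate}
\end{theorem}

In Proposition \ref{prop:examples}(1) and (2) one can take $k=s+1-w$, so only the last $w$ layers escape, however large $s$ is. Some loss is unavoidable, because a homomorphism can be multiplied by any cocycle with values in the centre of $H$.

A \emph{wrapping map} is a Lipschitz map $f\colon G\to H$ between groups of equal dimension such that the averages of $f^*\mathrm{vol}_H$ over large balls have positive upper limit. Manin and Young ask whether its existence forces $G\cong H$, and note that the proof for quasi-isometries is not known to apply \cite[Section 1.3]{MY}.

\begin{corollary}\label{cor:wrapping}
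If a simply connected nilpotent Lie group $G$ admits a wrapping map to a deep group $H$, then $G\cong H$.
\end{corollary}

\subsection{Measure equivalence versus orbit equivalence}

The third part of Problem \ref{prob} has a negative answer.

\begin{theorem}\label{thm:OE}
There is a simply connected $3$-step nilpotent Lie group admitting lattices, in which $L^{36}$ OE lattices have the same covolume. In particular, if $\Gamma$ is a lattice in it and $\Lambda<\Gamma$ is a proper subgroup of finite index, then
\[
p_{OE}(\Gamma,\Lambda)\leq 36\qquad\text{and}\qquad p_{ME}(\Gamma,\Lambda)=\infty.
\]
\end{theorem}

The corresponding phenomenon for bilipschitz equivalence, that is for $L^\infty$ OE, was recently found by Burago \cite{Bur} using the cohomology ring.

\subsection{The method: inducing non-central extensions}

Our starting point is the idea of \cite[Section 9]{DLT} to induce an extension of $H$ along $\alpha$ and to identify its leading term by a scaling limit. There the extension is central and the induced cocycle is averaged over $X$. We induce the extension $\hh$, on whose kernel $H$ acts non-trivially, and we do not average. Each relation of $G$ then gives a vector in a Banach representation of $G$ whose norm grows with degree at most $k-1$.

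Non-resonance implies that a power of the sub-Laplacian, applied to a relation of degree $s+1$, is a consequence of relations of degree at most $w$. This gains $s+1-w\geq k$ derivatives, which beats the growth of the representation. A heat flow therefore converges to vectors spanning a finite dimensional subrepresentation. As in the superrigidity theorems of Margulis and Zimmer \cite{Zim}, such a subrepresentation produces a homomorphism.

What remains of the cocycle takes values in $\gamma_kH$. If this group has step at most two, the obstruction to lifting the homomorphism is quadratic, and we remove it by a reduced cohomology argument in the spirit of \cite{Sha,Sau}. Averaging cannot be expected to do the whole job, since averaged pullbacks do not preserve secondary cohomology operations \cite{MY}.

\subsection{Structure}
Section \ref{sec:cocycles} replaces cocycles by flat connections. Section \ref{sec:relations} proves the gain of derivatives, and Section \ref{sec:induction} constructs the finite dimensional subrepresentation. Theorems \ref{thm:super} and \ref{thm:ME} and Corollary \ref{cor:wrapping} are proved in Section \ref{sec:rigidity}. Section \ref{sec:examples} treats the examples, Section \ref{sec:lattices} proves Theorem \ref{thm:OE}, and Section \ref{sec:questions} contains some questions.

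\subsection{Notation and conventions}
We write $\gamma_j$ for the lower central series, $\gr_j=\gamma_j/\gamma_{j+1}$, $L'=[L,L]$ and $L''=[L',L']$. We identify a simply connected nilpotent group $H$ with its Lie algebra $\fh$ and fix complements $\fh_j$ of $\gamma_{j+1}\fh$ in $\gamma_j\fh$. The component of $h$ in $\fh_j$ is $h_j$, and $\delta_t$ multiplies it by $t^j$. Coordinates on $\fh_j$ have weight $j$. The $j$-th component of a product is a polynomial of weighted degree at most $j$ in the factors, and $\|h_j\|\lesssim(1+|h|)^j$. Here $\lesssim$ means inequality up to a constant factor.

\section{Integrable cocycles and flat connections}\label{sec:cocycles}

We refer to \cite[Section 2]{DLT} for ME and OE couplings. A cocycle $c(g,x)$ in the left action convention used there becomes one in ours by setting $\alpha(x,g)=c(g^{-1},x)^{-1}$. For an $L^p$ cocycle with $p\geq 1$, the function $g\mapsto\big\||\alpha(\cdot,g)|\big\|_p$ is measurable and subadditive. It is therefore locally bounded \cite[Appendix A]{BFS}, and
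\begin{equation}\label{eq:growth}
\big\||\alpha(\cdot,g)|\big\|_p\lesssim 1+|g|.
\end{equation}

We will use the following result of Cantrell \cite{Can}, which builds on \cite{Aus}. For Lie groups see \cite[Proposition 9.2 and Section A.5]{DLT}.

\begin{theorem}[Cantrell]\label{thm:cantrell}
Let $\alpha$ be an $L^1$ cocycle over an ergodic action, between simply connected nilpotent Lie groups $G$ and $H$ or between lattices in them. There is a graded homomorphism $\Phi\colon\gr(G)\to\gr(H)$ such that $\delta_{1/n}g_n\to g$ implies $\delta_{1/n}\alpha(\cdot,g_n)\to\Phi(g)$ in probability. If $\alpha$ comes from an $L^1$ ME coupling, then $\Phi$ is an isomorphism.
\end{theorem}

Applying this to the powers of an element and using the mean ergodic theorem, we see that the first layer of $\Phi$ is the mean of $\alpha$.

For the rest of this section, $G$ and $H$ are simply connected nilpotent Lie groups, $H$ has step $s$, and $s\leq p<\infty$. For $1\leq j\leq p$ let $\cA_j$ be the space of smooth vectors of the representation of $G$ on $L^{p/j}(X)$. Then $\fg$ acts on each $\cA_j$, and $\int YF\,d\mu=0$ for $Y\in\fg$ and $F\in\cA_j$. The $\cA_j$ increase with $j$. By H\"older's inequality $\cA_i\cA_j\subset\cA_{i+j}$ for $i+j\leq p$, and the Leibniz rule holds.

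We call an $L^p$ cocycle \emph{smooth} if $g\mapsto\alpha(\cdot,g)_j$ is a smooth map $G\to L^{p/j}(X;\fh_j)$ for each $j$.

\begin{lemma}\label{lem:smooth}
Every $L^p$ cocycle is cohomologous to a smooth $L^p$ cocycle with the same mean.
\end{lemma}

\begin{proof}
We use the nilpotent centre of mass, as in \cite{BK}. If $\nu$ is a probability measure on $H$ with finite $s$-th moment, the equation $\int\log(b^{-1}h)\,d\nu(h)=0$ can be solved for $b$ one layer at a time. The solution is unique, and $b_j$ is a polynomial of total weighted degree at most $j$ in the moments $\int Q\,d\nu$ of the monomials $Q$. By uniqueness it commutes with left translations.

Fix a probability density $\chi\in C_c^\infty(G)$ and let $b(x)$ be the centre of mass of the image of $\chi$ under $\alpha(x,\cdot)$. By the cocycle identity, $\alpha(x,g)b(xg)$ is given by the same polynomials in
\[
m_Q(x,g)=\int_G\chi(g^{-1}g')\,Q(\alpha(x,g'))\,dg'.
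\]
By \eqref{eq:growth}, $g\mapsto m_Q(\cdot,g)$ is smooth with values in $L^{p/\deg Q}(X)$. So $b(x)^{-1}\alpha(x,g)b(xg)$ is smooth. The mean is unchanged because $b_1$ is integrable.
\end{proof}

The \emph{connection} of a smooth cocycle is $\omega(Y)=\frac{d}{dt}\big|_{t=0}\alpha(\cdot,\exp tY)$, for $Y\in\fg$. The cocycle identity shows that $g\mapsto\omega(xg)$ is the pullback of the Maurer--Cartan form of $H$ by $\alpha(x,\cdot)$. Hence $\omega(Y)_j\in\cA_j\otimes\fh_j$, and
\begin{equation}\label{eq:MC}
Y\omega(Y')-Y'\omega(Y)-\omega([Y,Y'])+[\omega(Y),\omega(Y')]=0.
\end{equation}
The differential of the mean is $M(Y)=\int\omega(Y)_1\,d\mu$. By Fubini's theorem and the Sobolev embedding, smooth vectors may be taken to be smooth along almost every orbit.

The next lemma is a standard vanishing statement for reduced cohomology (compare \cite{Sha}). We write $d$ for the Chevalley--Eilenberg differential.

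\begin{lemma}\label{lem:reduced}
Let $(\pi,\cH)$ be a unitary representation of $G$ without non-zero invariant vectors, and let $\fv$ be a finite dimensional nilpotent $\fg$-module. Every $1$-cocycle $\eta\colon\fg\to\cH^\infty\otimes\fv$ is a limit in norm of coboundaries $d\xi$ with $\xi\in\cH^\infty\otimes\fv$.
\end{lemma}

\begin{proof}
Choose a basis $(Z_i)$ of $\fg$ with $[\fg,Z_i]\subset\langle Z_1,\dots,Z_{i-1}\rangle$. Let $\cH_i$ be the $G$-invariant subspace fixed by $\exp\langle Z_1,\dots,Z_i\rangle$. Then $\cH$ is the sum of the $\cH_{i-1}\ominus\cH_i$, and we may assume that it is one of them. With $Z=Z_i$, the group $\pi(\exp\R Z)$ now commutes with $\pi(G)$ and has no invariant vector. Its spectral projections $P_\varepsilon$ for the sets $\{\varepsilon\leq|t|\leq1/\varepsilon\}$ commute with $\pi(G)$ and tend strongly to the identity.

On cochains, the Lie derivative $\mathcal L_Z$ is the sum of $\pi(Z)$ and a nilpotent operator on $\Lambda^*\fg^*\otimes\fv$. It is therefore invertible on cochains with values in $P_\varepsilon\cH^\infty\otimes\fv$. It commutes with $d$, so Cartan's formula gives $P_\varepsilon\eta=d\big(\mathcal L_Z^{-1}P_\varepsilon\eta(Z)\big)$.
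\end{proof}

\section{Relations of non-resonant groups}\label{sec:relations}

Let $G$ be $w$-non-resonant of step at most $s$, where $w\leq s$. Choose $X_1,\dots,X_m\in\fg$ projecting to a basis of $\gr_1\fg$. In the complex case we take this basis of the form $e_1,ie_1,e_2,ie_2,\dots$. Let $\ff=\bigoplus\ff_j$ be the free Lie algebra on the $X_i$ and let $\fr$ be the kernel of $\ff\to\fg$. Thus $\ff_{>s}\subset\fr$. Set
\[
\Delta=X_1^2+\dots+X_m^2.
\]
It acts on every $\ff$-module, and in particular on $\ff$ by the adjoint action. We write $I^n\fr$ for the span of the elements $\ad X_{i_1}\cdots\ad X_{i_n}(P)$ with $P\in\fr$. The goal of this section is the following.

\begin{proposition}\label{prop:gain}
There is $N\geq1$ such that $\Delta^N\ff_{s+1}\subset I^{2N+s+1-w}\fr+[\fr,\fr]$.
\end{proposition}

We first need a finiteness criterion. It is a relative of Tanaka's criterion for the finiteness of prolongations \cite{Tan}.

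\begin{lemma}\label{lem:finite}
Let $\fn$ be a finite dimensional, positively graded real Lie algebra and let $B$ be a finitely generated graded $\fn$-module. If $B/\fn'B$ is finite dimensional, then so is $B$.
\end{lemma}

\begin{proof}
We use induction on $\dim\fn'$, the case $\fn'=0$ being trivial. Let $Z\in\fn'$ be non-zero, homogeneous and central. By induction $B/ZB$ is finite dimensional, so the graded $\R[Z]$-module $B$ is finitely generated. Then $B\otimes_{\R[Z]}\R(Z)$ is a finite dimensional representation of $\fn$ over the field $\R(Z)$. On it $Z$ acts as a non-zero scalar, and has trace zero since it is a sum of commutators. So this representation vanishes. Hence $B$ is a finitely generated torsion $\R[Z]$-module, and is finite dimensional.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $L$ be the Lie algebra attached to $G$ and $w$ in Definition \ref{def}. Some power $\Delta^{N_0}$ annihilates $B=L_{>s}/[L_{>s},L_{>s}]$.
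\end{lemma}

\begin{proof}
Suppose that $L/L''$ is finite dimensional. Then the graded Lie algebra $L'$ is generated by finitely many homogeneous elements. So $L_u\subset[L',L_{>s}]$ for all large $u$. Now $B$ is a module over $\fn=L/L_{>s}$, generated by $L_{s+1}$, and $B/\fn'B=L_{>s}/[L',L_{>s}]$. By Lemma \ref{lem:finite}, $B$ is finite dimensional. As $\Delta$ raises degrees, it is nilpotent on $B$.

Suppose instead that $\gr\fg$ is complex, with complex structure $J$ on $V=\gr_1\fg$. The quadratic relations $[JX,Y]=[X,JY]$ hold in $L$. They say that the eigenspaces $V^{1,0}$ and $V^{0,1}$ of $J$ commute in $L\otimes\C$. So $L\otimes\C$ is the sum of the two commuting subalgebras which they generate, and $\ad Z\ad\overline Z=\ad\overline Z\ad Z=0$ for $Z\in V^{1,0}$. By our choice of basis, $\Delta$ is a linear combination of such operators. Hence $\Delta L=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gain}]
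Let $(\rho_a)$ be a homogeneous basis of the relations of $\gr\fg$ of degree at most $w$. Each $\rho_a$ is the lowest degree term of some $\widetilde\rho_a\in\fr$. Let $u>s$ and $P\in\ff_u$. By Lemma \ref{lem:kill},
\[
\Delta^{N_0}P\in\sum_aD_a\rho_a+[\ff_{>s},\ff_{>s}],
\]
where $D_a$ is a homogeneous polynomial in the $\ad X_i$ of degree $u+2N_0-\deg\rho_a$. Replacing $\rho_a$ by $\widetilde\rho_a$ creates an error of degree greater than $u+2N_0$. Therefore
\[
\Delta^{N_0}\ff_{\geq u}\subset I^{u+2N_0-w}\fr+[\fr,\fr]+\ff_{\geq u+2N_0+1}.
\]
Apply this $n=s+1-w$ times, starting from $u=s+1$, and put $N=nN_0$. We get
\[
\Delta^N\ff_{s+1}\subset I^{2N+n}\fr+[\fr,\fr]+\ff_{\geq s+1+2N+n}.
\]
The last summand lies in $I^{2N+n}\fr$, because $\ff_{>s}\subset\fr$.
\end{proof}

\section{Inducing a non-central extension}\label{sec:induction}

In this section we work under the assumptions of Theorem \ref{thm:super}, with $p=4s^2$. By Lemma \ref{lem:smooth} we may assume that $\alpha$ is smooth. Let $\omega$ be its connection.

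\subsection{The induced representation}

Put $c=s+k$, so that $c<2s$. Dividing by $\gamma_{c+1}\hh$ does not affect Definition \ref{def}(2), so we assume that $\hh$ has step at most $c$. Then
\[
\fa=\gamma_{s+1}\hh=\hh_{s+1}\oplus\dots\oplus\hh_c
\]
is abelian. It is thus an $H$-module, on which $\gamma_kH$ acts trivially. We choose the complements so that $\hh_j$ projects onto $\fh_j$ for $j\leq s$. This defines a linear section $\iota\colon\fh\to\hh$.

Define a Banach space and a representation of $G$ on it by
\[
\cE=\bigoplus_{j=s+1}^{c}L^{p/j}(X;\hh_j),\qquad(\Pi(g)\xi)(x)=\alpha(x,g)\cdot\xi(xg).
\]
The block $\hh_i\to\hh_j$ of the action of $h\in H$ vanishes for $j<i$, and is otherwise a polynomial in $h$ of weighted degree at most $j-i\leq k-1$. By H\"older's inequality and \eqref{eq:growth}, $\Pi$ is strongly continuous and
\begin{equation}\label{eq:Pi}
\|\Pi(g)\|\lesssim(1+|g|)^{k-1}.
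\end{equation}
Since $\alpha$ is smooth, the smooth vectors are $\cE^\infty=\bigoplus_{j>s}\cA_j\otimes\hh_j$. The derived action is
\[
\Pi(Y)\xi=Y\xi+[\iota\omega(Y),\xi].
\]
We call $\xi_{s+1}$ the \emph{leading term} of $\xi$, and view it as a function with values in $\gr_{s+1}\hh$. Taking leading terms intertwines $\Pi$ with the untwisted action of $G$ on functions.

Next we attach vectors to relations. The Lie algebra $\fg$ acts by derivations on the Lie algebra $\mathfrak L=\bigoplus_{j=1}^c\cA_j\otimes\hh_j$. There is a unique homomorphism
\[
\ff\to\fg\ltimes\mathfrak L,\qquad P\mapsto(\overline P,\lambda(P)),
\]
sending $X_i$ to $(X_i,\iota\omega(X_i))$. Explicitly,
\begin{equation}\label{eq:lambda}
\lambda([P,Q])=\overline P\lambda(Q)-\overline Q\lambda(P)+[\lambda(P),\lambda(Q)].
\end{equation}
Comparison with \eqref{eq:MC} shows that $\lambda(P)=\omega(\overline P)$ modulo $\fa$. Hence $\lambda(\fr)\subset\cE^\infty$. By \eqref{eq:lambda}, $\lambda$ vanishes on $[\fr,\fr]$, and $\lambda([X_i,P])=\Pi(X_i)\lambda(P)$ for $P\in\fr$.

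Write $X^J=X_{j_1}\cdots X_{j_n}$ and $|J|=n$. Since $k\leq s+1-w$, Proposition \ref{prop:gain} shows that for each $P\in\ff_{s+1}$ the vector $\xi=\lambda(P)$ satisfies
\begin{equation}\label{eq:gain}
\Pi(\Delta^N)\xi=\sum_{|J|=2N+k}\Pi(X^J)\zeta_J\qquad\text{for some }\zeta_J\in\cE^\infty.
\end{equation}

\subsection{The heat flow}

\begin{lemma}\label{lem:heat}
If $\xi\in\cE^\infty$ satisfies \eqref{eq:gain}, then there is $\xi^\infty\in\cE^\infty$ such that $\Pi(X^J)\xi^\infty=0$ whenever $|J|\geq k$, and such that the leading terms of $\xi$ and $\xi^\infty$ have the same integral.
\end{lemma}

\begin{proof}
View $\Pi$ as a representation of the free $s$-step nilpotent Lie group on the $X_i$, and let $h_t$ be the heat kernel of $\Delta$ on that group. It is the $L^1$-normalised dilate by $\sqrt t$ of a Schwartz function of integral one \cite[Chapter 1]{FS}. By \eqref{eq:Pi}, the operator $\Pi(h_t)=\int h_t(g)\Pi(g)\,dg$ is defined.

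Composing $\Pi(h_t)$ with $\Pi(X_i)$ on the left or on the right amounts to differentiating $h_t$ along a right or a left invariant vector field, homogeneous of degree one. Scaling and \eqref{eq:Pi} thus give, for $t\geq1$ and $\zeta\in\cE^\infty$,
\begin{equation}\label{eq:heat}
\|\Pi(X^J)\Pi(h_t)\Pi(X^K)\zeta\|\lesssim t^{(k-1-|J|-|K|)/2}\|\zeta\|,
\end{equation}
with a constant depending on $J$ and $K$. Set
\[
\xi^t=\sum_{i=0}^{N-1}\frac{(-t)^i}{i!}\,\Pi(h_t)\Pi(\Delta^i)\xi.
\]
Since $\frac{d}{dt}\Pi(h_t)\zeta=\Pi(h_t)\Pi(\Delta)\zeta$, the derivative telescopes:
\[
\frac{d}{dt}\xi^t=\frac{(-t)^{N-1}}{(N-1)!}\,\Pi(h_t)\Pi(\Delta^N)\xi.
\]
By \eqref{eq:gain} and \eqref{eq:heat}, for every $J$,
\[
\Big\|\Pi(X^J)\frac{d}{dt}\xi^t\Big\|\lesssim t^{N-1}\,t^{(k-1-2N-k)/2}=t^{-3/2}.
\]
The $X_i$ generate $\fg$, so $\xi^t$ converges in the Fr\'echet space $\cE^\infty$ to some $\xi^\infty$. If $|J|\geq k$, then \eqref{eq:heat} gives $\|\Pi(X^J)\xi^t\|\lesssim t^{-1/2}$, so $\Pi(X^J)\xi^\infty=0$. Finally, the integral of the leading term is a continuous $G$-invariant map on $\cE$. It therefore takes the same value on $\xi$, on every $\xi^t$ and on $\xi^\infty$.
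\end{proof}

\subsection{The leading term}

We still have to see that $\xi^\infty$ is not zero. The next lemma plays the role of \cite[Lemma 9.7]{DLT}. Recall that $M\colon\fg\to\gr_1\fh=\gr_1\hh$ is the differential of the mean.

\begin{lemma}\label{lem:leading}
For $P\in\ff_{s+1}$ we have $\int\lambda(P)_{s+1}\,d\mu=P(MX_1,\dots,MX_m)$ in $\gr\hh$.
\end{lemma}

\begin{proof}
We may divide by $\gamma_{s+2}\hh$, so that $\fa=\gr_{s+1}\hh$ is central. We may also assume that $P$ is an iterated bracket of $s+1$ generators.

We first express the integral as an average holonomy. Put
\[
\sigma(Y,Y')=[\iota\omega(Y),\iota\omega(Y')]-\iota[\omega(Y),\omega(Y')]\in\cA_{s+1}\otimes\fa.
\]
Along an orbit, $\sigma$ is the curvature of the $\hh$-valued form $\iota\omega$. It is closed, so $\overline\sigma=\int\sigma\,d\mu$ is a $2$-cocycle on $\fg$. Let $\widetilde\fg=\fg\oplus\fa$ be the corresponding central extension, which has step at most $s+1$. Writing $\lambda(Q)=\iota\omega(\overline Q)+z(Q)$, we get from \eqref{eq:lambda} and \eqref{eq:MC} that
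\[
z([Q,Q'])=\overline Qz(Q')-\overline{Q'}z(Q)+\sigma(\overline Q,\overline{Q'}).
\]
Hence $Q\mapsto(\overline Q,\int z(Q)\,d\mu)$ is a homomorphism $\ff\to\widetilde\fg$. In other words, $\int\lambda(P)\,d\mu$ is the value of $P$ on the elements $(X_i,0)$ of $\widetilde\fg$.

Consider the iterated group commutator with the same pattern as $P$. It is a word in letters $Y_1,\dots,Y_n\in\{\pm X_1,\dots,\pm X_m\}$. Let $\ell_t\colon[0,n]\to G$ start at $1$ and have left invariant velocity $tY_i$ on $[i-1,i]$. This is a loop, since $G$ has step at most $s$. Let $u_t(x)\in\fa$ be the holonomy of $g\mapsto\iota\omega(xg)$ along $\ell_t$.

A connection with central curvature becomes flat when one subtracts a primitive of the curvature. So its holonomy is the integral of the curvature over a disc bounded by the loop. By Fubini's theorem, $\int u_t\,d\mu$ is the integral of $\overline\sigma$ over this disc. This is in turn the holonomy of the constant form $Y\mapsto(Y,0)\in\widetilde\fg$, which is our commutator evaluated on the elements $\exp t(X_i,0)$. Thus
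\begin{equation}\label{eq:hol}
\int u_t\,d\mu=t^{s+1}\int\lambda(P)\,d\mu.
\end{equation}

We now let $t\to\infty$. The element $t^{-s-1}u_t(x)$ is the endpoint of the path with left invariant velocity
\[
v_t(x,\theta)=\sum_jt^{1-j}\,\iota\omega(Y_i)_j\big(x\ell_t(\theta)\big),\qquad\theta\in[i-1,i],
\]
for the bracket $\delta_{1/t}[\delta_t\,\cdot,\delta_t\,\cdot]$, which converges to that of $\gr\hh$. This endpoint is a linear combination of iterated integrals of the components of $v_t$, of total weight at most $s+1$. The coefficients depend continuously on the bracket. The $j$-th component of $v_t$ is bounded in $L^{p/j}(X\times[0,n])$, and tends to zero there if $j\geq2$.

The form $\omega_1-M$ is closed and has mean zero. By ergodicity and Lemma \ref{lem:reduced}, it is an $L^2$ limit of forms $d\xi$. The average of $Y\xi$ over a long segment of the flow of $Y$ tends to zero in $L^2$. So for each $\theta$, the integral $\int_0^\theta v_t$ converges in probability to the integral of the velocity which equals $MY_i$ on $[i-1,i]$. The bounds above give equicontinuity, so the convergence is uniform in $\theta$, in probability.

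Iterated integrals are continuous under uniform convergence of paths of bounded length. Therefore $t^{-s-1}u_t$ converges in probability to the commutator of the elements $\exp MX_i$ in the graded group, that is to $P(MX_1,\dots,MX_m)$. By H\"older's inequality $t^{-s-1}u_t$ is bounded in $L^{p/(s+1)}$, and $p>s+1$. So the convergence holds in $L^1$, and \eqref{eq:hol} concludes the proof.
\end{proof}

\begin{proposition}\label{prop:W}
There is a finite dimensional subspace $W\subset\cE^\infty$ which is invariant under $G$ and on which $G$ acts unipotently, such that the leading terms of its elements are constant functions and span $\gr_{s+1}\hh$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:heat} to $\xi=\lambda(P)$ for $P$ in a basis of $\ff_{s+1}$, and let $W$ be spanned by all the vectors $\Pi(X^J)\xi^\infty$. This is a finite dimensional nilpotent $\fg$-module. By Taylor's formula it is $G$-invariant.

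The leading term of an element of $W$ has a polynomial orbit in an isometric representation. It is therefore invariant, hence constant by ergodicity. By Lemma \ref{lem:leading}, these constants include all the $P(MX_1,\dots,MX_m)$. They span $\gr_{s+1}\hh$ because $M$ is surjective.
\end{proof}

\section{From cocycles to homomorphisms}\label{sec:rigidity}

\subsection{Straightening the cocycle}

We keep the notation of Section \ref{sec:induction}.

\begin{proposition}\label{prop:straight}
There are a homomorphism $\overline\varphi\colon G\to H/\gamma_kH$ and a map $b\colon X\to H$ with $b_j\in\cA_{cj}\otimes\fh_j$ for all $j$, such that $b(x)^{-1}\alpha(x,g)b(xg)=\overline\varphi(g)$ modulo $\gamma_kH$.
\end{proposition}

\begin{proof}
Let $\pi$ be the representation of $G$ on $W$. Choosing representatives for a basis of $W$ defines evaluation maps $E(x)\in\Hom(W,\fa)$. For every $g$ and almost every $x$,
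\begin{equation}\label{eq:equiv}
\alpha(x,g)E(xg)=E(x)\pi(g).
\end{equation}
The group $G\times H$ acts unipotently on $\Hom(W,\fa)$ by $(g,h)E=hE\pi(g)^{-1}$. By \eqref{eq:equiv}, the orbit of $E(x)$ is a $G$-invariant function of $x$. Orbits of an algebraic action are locally closed, so ergodicity implies that almost all $E(x)$ lie in the orbit of a single $E_0$ \cite[Sections 2.1 and 3.1]{Zim}. By Proposition \ref{prop:W}, the leading terms of the elements of $E_0(W)$ span $\gr_{s+1}\hh$.

The stabiliser $S$ of $E_0$ is a unipotent algebraic group, so its projection $G_0$ to $G$ is closed and connected. The $H$-orbit of $E(x)$ defines an equivariant map $X\to G/G_0$, and hence an invariant probability measure on $G/G_0$. If $G_0$ were proper, it would lie in the kernel of a surjection $G\to\R$, and we would get a translation invariant probability measure on $\R$. So $G_0=G$, and $E(x)\in HE_0$ almost surely.

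Next, $S\cap H=\gamma_kH$. Indeed, $\gamma_kH$ acts trivially on $\fa$. Conversely, if $Y\in\gamma_j\fh$ annihilates $E_0(W)$ and $j<k$, then its class in $\gr_j\hh$ commutes with $\gr_{s+1}\hh$, so $Y\in\gamma_{j+1}\fh$.

It follows that $S/\gamma_kH$ is the graph of a homomorphism $\overline\varphi$, with $\overline\varphi(g)E_0=E_0\pi(g)$. It also follows that $E(x)=b(x)E_0$ for a unique $b(x)\in\fh_1\oplus\dots\oplus\fh_{k-1}$. Substituting in \eqref{eq:equiv} gives the required identity.

To estimate $b$, choose elements $e_a\in E_0(W)$ whose leading terms $\overline e_a$ span $\gr_{s+1}\hh$. For $j<k$, the component of $b\cdot e_a$ in $\hh_{s+1+j}$ is the graded bracket $[b_j,\overline e_a]$ plus a polynomial of weighted degree at most $j$ in $b_1,\dots,b_{j-1}$. This component has coefficients in $\cA_c$, and the linear map $b_j\mapsto([b_j,\overline e_a])_a$ is injective. By induction $b_j\in\cA_{cj}\otimes\fh_j$.
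\end{proof}

\subsection{Lifting across an ideal of step two}

The next result needs neither non-resonance nor extendability.

\begin{proposition}\label{prop:lift}
Let $\omega$ be an $\fh$-valued solution of \eqref{eq:MC} over an ergodic action, whose coefficients are smooth vectors of $L^2(X)$. Suppose that $\omega$ is constant modulo an ideal $\fn$ with $[\fn,\fn']=0$. Then there is a homomorphism $\fg\to\fh$ equal to $\int\omega\,d\mu$ modulo $\fn'$.
\end{proposition}

\begin{proof}
Put $\varphi_0=\int\omega\,d\mu$ and $\eta=\omega-\varphi_0$. Then $\eta$ has mean zero and takes values in $\fn$. Let $\kappa(Y,Y')=[\varphi_0Y,\varphi_0Y']-\varphi_0[Y,Y']$. Integrating \eqref{eq:MC} gives
\[
\kappa(Y,Y')=-\int[\eta(Y),\eta(Y')]\,d\mu\in\fn'.
\]
As $\fn'$ centralises $\fn$, the map $\ad\circ\varphi_0$ is a nilpotent action of $\fg$ on $\fn$ by derivations. Put $\fv=\fn/\fn'$. The bracket induces an equivariant map $\fv\times\fv\to\fn'$.

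Modulo $\fn'$, equation \eqref{eq:MC} says that the image $\overline\eta$ of $\eta$ is a $1$-cocycle with values in $L^2_0(X)^\infty\otimes\fv$. By Lemma \ref{lem:reduced}, $\overline\eta=\lim d\xi_n$ in $L^2$. Define $\nu_n\colon\fg\to\fn'$ by $\nu_n(Y)=\frac12\int[\xi_n,\overline\eta(Y)]\,d\mu$. Since $d\overline\eta=0$, the Leibniz rule yields
\[
d\nu_n(Y,Y')=\frac12\int\Big([d\xi_n(Y),\overline\eta(Y')]-[d\xi_n(Y'),\overline\eta(Y)]\Big)d\mu\longrightarrow-\kappa(Y,Y').
\]
The coboundaries in $\Lambda^2\fg^*\otimes\fn'$ form a finite dimensional, hence closed, subspace. So $\kappa+d\nu=0$ for some linear map $\nu\colon\fg\to\fn'$. Since $\fn'$ is abelian, this says exactly that $\varphi_0+\nu$ is a homomorphism.
\end{proof}

\subsection{Proofs of the rigidity results}

\begin{proof}[Proof of Theorem \ref{thm:super}]
Part (1) follows from Lemma \ref{lem:smooth} and Proposition \ref{prop:straight}. The cocycle $b(x)^{-1}\alpha(x,g)b(xg)$ is a smooth $L^{p/c}$ cocycle with the same mean as $\alpha$. As $p/c\geq2s$, the coefficients of its connection are smooth vectors of $L^2(X)$. Modulo $\fn=\gamma_k\fh$, this connection is the differential of $\overline\varphi$. If $3k>s$, then $[\fn,\fn']=0$, and Proposition \ref{prop:lift} gives a homomorphism $\varphi$ which lifts $\overline\varphi$ and projects to the mean. A homomorphism to $H$ which is onto $H/[H,H]$ is onto $H$.
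\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ME}]
The implications $(4)\Rightarrow(3)\Rightarrow(2)\Rightarrow(1)$ are standard, see \cite[Section 1]{DLT}. Assume (1). Volume growth is invariant under $L^1$ ME by Bowen's theorem \cite[Theorem A.2]{DLT}, so $G$ has polynomial growth. Composing with an $L^\infty$ coupling preserves $L^p$ ME \cite[Section 1.1]{DLT}, so we may replace $G$ by its Losert--Malcev completion.

Passing to an ergodic component of the coupling, we obtain an $L^{4s^2}$ cocycle $X\times G\to H$ over an ergodic action. By Theorem \ref{thm:cantrell}, its mean is surjective and $\gr(G)\cong\gr(H)$. Non-resonance, the step and the dimension depend only on the Carnot group. So Theorem \ref{thm:super}(2) provides a surjective homomorphism $G\to H$ between groups of equal dimension, which is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wrapping}]
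The group $G$ acts on maps $f\colon G\to H$ with $f(1)=1$ by $(fg)(g')=f(g)^{-1}f(gg')$. By \cite{AY} and \cite[Sections 1 and 2.1]{MY}, a wrapping map yields an ergodic invariant probability measure on a set of smooth, uniformly Lipschitz maps, for which the averaged pullback $H^*(\fh)\to H^*(\fg)$ is injective. In degree one, this says that the $L^\infty$ cocycle $\alpha(f,g)=f(g)$ has surjective mean. The homomorphism $\Phi$ of Theorem \ref{thm:cantrell} is then surjective, and is an isomorphism since the dimensions agree. We conclude as in the previous proof.
\end{proof}

\section{Examples of deep groups}\label{sec:examples}

In this section we prove Proposition \ref{prop:examples}.

\begin{proof}[Proof of Proposition \ref{prop:examples}(2) and (3)]
For (2), take $\hh=\fs\otimes\fm/\fm^{2s+2}$. As $\fs$ is perfect, $\gr_j\hh=\fs\otimes\fm^j/\fm^{j+1}$ for $j\leq 2s+1$, and $(\gr\fh)''$ contains all degrees at least $4$. So $H$ is $4$-non-resonant. Let $t$ be a non-zero-divisor of degree one. If $Y\in\gr_j\hh$, with $j\leq s$, commutes with $\fs\otimes t^{s+1}$, then $Yt^{s+1}=0$ because $\fs$ has trivial centre. Hence $Y=0$. We can thus take $k=s-3$, which exceeds $s/3$ for $s\geq5$.

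For (3), a complex group is $2$-non-resonant. Extendability is the injectivity of certain linear maps, so it passes to the complexification.
\end{proof}

For generic presentations we use relators with non-overlapping leading words, following Anick \cite{Ani}. For $\rho\in(\ff_w)^r$, write $L(\rho)=\ff/(\rho)$ and let $U(\rho)$ be its enveloping algebra.

\begin{lemma}\label{lem:generic}
Let $r\leq ab^{w-1}$, where $a,b\geq 1$ and $a+b=m-1$, and fix $s$. For $\rho$ in a non-empty Zariski open subset of $(\ff_w)^r$ the following hold.
\begin{enumerate}
\item In degrees at most $2s+1$, the Hilbert series of $U(\rho)$ is $(1-mt+rt^w)^{-1}$.
\item For $j\leq s$, no non-zero element of $L(\rho)_j$ commutes with $L(\rho)_{s+1}$.
\item For all $\tau\in(\ff_{>w})^r$, the surjection $L(\rho)\to\gr\big(\ff/(\rho+\tau)\big)$ is bijective in degrees at most $2s+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
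We begin with one example. Order the generators $x_1<\dots<x_m$, and order words of equal length lexicographically. Call the last $a$ generators large, and the $b$ generators $x_2,\dots,x_{b+1}$ small. Take $r$ distinct relators $[\cdots[[x,y_1],y_2],\dots,y_{w-1}]$ with $x$ large and the $y_i$ small. Their leading words $xy_1\cdots y_{w-1}$ do not overlap. By the diamond lemma \cite{Ber}, the words containing none of them form a basis of $U(\rho)$. Call these words normal. Counting them gives (1).

Let $0\neq Y\in L(\rho)_j$ have leading normal word $u$, where $j\leq s$. The element $Y'=(\ad x_m)^sx_1$ has leading word $x_m^sx_1$. If $u\neq x_m^j$, the leading word of $[Y',Y]$ is $x_m^sx_1u$. Otherwise it is $x_m^{s+j}x_1$. Both words are normal, so $[Y',Y]\neq0$. This proves (2) for the example.

Now let $\rho$ and $\tau$ be arbitrary, put $\fl=\ff/(\rho+\tau)$, and let $u_n$ be the codimension of the $(n+1)$-st power of the augmentation ideal of $U(\fl)$. The Golod--Shafarevich--Vinberg inequality \cite{Vin} states that, coefficientwise,
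\[
(1-mt+rt^w)\sum_{n\geq 0} u_nt^n\geq(1-t)^{-1}.
\]
By the example, $(1-mt+rt^w)^{-1}=\sum c_nt^n$ has non-negative coefficients. Multiplying by it gives $u_n\geq c_0+\dots+c_n$. By semicontinuity, $\dim U(\rho)_n\leq c_n$ for $n\leq2s+1$ on a Zariski neighbourhood of the example. On that neighbourhood, the surjections $U(\rho)\to U(\gr\fl)\to\gr U(\fl)$ must therefore be bijective in these degrees. This gives (1) and (3). By the Poincar\'e--Birkhoff--Witt theorem the spaces $L(\rho)_n$, $n\leq 2s+1$, have constant dimension there, so (2) is an open condition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}(1)]
Put $k=s+1-w$, so that $k>s/3$. By Lemma \ref{lem:generic}, for generic $\rho$ the group $H$ has step $s$, is $k$-extendable, and $\gr\fh=L(\rho)/L(\rho)_{>s}$. As $s\geq w$, the Lie algebra $L$ of Definition \ref{def} is $L(\rho)$. It remains to see that $L'/L''$ is generically finite dimensional.

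Let $V=\ff_1$ and let $S$ be the symmetric algebra of $V$. The $S$-module $\ff'/\ff''$ is the kernel of the multiplication $S\otimes V\to S$. It is generated in degree $2$, and is locally free of rank $m-1$ away from the origin of $V_\C^*$. Hence $\ff_w\otimes\C$ maps onto its fibre at each non-zero point. The $r$-tuples which do not span a given fibre have codimension $r-m+2\geq m$, while the points to be considered form a projective space of dimension $m-1$. So a generic $\rho$ spans all the fibres. Then $L'/L''$, which is the quotient of $\ff'/\ff''$ by the submodule generated by $\rho$, is supported at the origin. It is thus finite dimensional.
\end{proof}

\section{Orbit equivalence between lattices}\label{sec:lattices}

\begin{proposition}\label{prop:unimod}
For every $s\geq3$ there is a deep non-Carnot group $H$ of step $s$ which has lattices and whose automorphisms all preserve the Haar measure.
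\end{proposition}

\begin{proof}
We use Proposition \ref{prop:examples}(1) with $w=2$, $m=23$ and $r=115\leq 11^2$. Let $V=\ff_1$ and let $R\subset\Lambda^2V$ be the span of $\rho$. It has codimension $q=138$.

\emph{A generic $R$ is preserved by no non-scalar semisimple $D\in\mathfrak{gl}(V_\C)$.} Let $D$ have eigenvalues $d_i$, with $d_1\neq d_2$. As $d_1+d_i\neq d_2+d_i$ for $i\geq3$, each eigenspace of $D$ in $\Lambda^2V_\C$ has codimension at least $21$. Consider the invariant $r$-planes which meet the $i$-th eigenspace in dimension $r_i$ and codimension $q_i$. In the Grassmannian they have codimension $\sum_{i\neq j}r_iq_j$.

Let $q_1$ be the largest $q_i$. This codimension is at least $r(q-q_1)$ and at least $(r-r_1)q_1$. If $q-q_1\geq5$, the first bound is at least $575$. Otherwise $r-r_1\geq17$ and the second is at least $17\cdot134$. Both exceed $\dim GL(V)=529$. Up to $GL(V_\C)$ only finitely many eigenspace decompositions occur, so the claim follows. We fix a generic rational $\rho$ and put $L=L(\rho)$.

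\emph{For generic $\tau\in(\ff_s)^r$ the algebra $\fh$ is not Carnot.} If it is, then the first layer of a Carnot grading has a basis $x_i+y_i$ with $y_i\in\fh'$, and $\rho(x+y)=0$ in $\fh$. We can take the $y_i$ in a fixed graded complement of the ideal $(\rho)$ in $\ff$. Since $\gamma_3\fh$ is canonically $L_3\oplus\dots\oplus L_s$, we get $\tau=\rho(x+y)-\rho(x)$ in $L/L_{>s}$. The right hand side does not involve the components of $y$ of degree $s$. So the class of $\tau$ in $(L_s)^r$ lies in the image of a polynomial map on a space of dimension $m\sum_{2\leq j<s}\dim L_j$.

By Lemma \ref{lem:generic}(1) and Witt's formula, for $j\leq s$,
\[
j\dim L_j=\sum_{e\mid j}\operatorname{M\ddot ob}(j/e)\,(u^e+v^e),
\]
where $u\approx15.65$ and $v\approx7.35$ are the roots of $t^2-23t+115$. For $j\geq2$ the proper divisors contribute at most $3u^{j/2}\leq v^j$ in absolute value. Hence $u^j\leq j\dim L_j\leq2u^j$, and $\dim L_{j+1}\geq2\dim L_j$. So our space has dimension at most $m\dim L_s<r\dim L_s$, which proves the claim. We fix a generic rational $\tau$. Then $H$ has lattices.

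The semisimple part of a derivation of $\fh$ is a derivation. Its action on $V$ preserves $R$, so it is a scalar. If this scalar were non-zero, the eigenspaces would form a Carnot grading. Thus all derivations are nilpotent. The algebraic group $\operatorname{Aut}(\fh)$ has finitely many components, so $|\det|$ is trivial on it.
\end{proof}

\begin{remark}\label{rem:lower}
The bracket of this $\fh$ differs from that of $\gr\fh$ only by a map $\Lambda^2V\to\gamma_s\fh$. So Cornulier's constant \cite{Cor} satisfies $e_H\leq2/s$. In this situation $p_{OE}(H,\gr(H))\geq1/e_H$ by \cite[Theorem 1.11]{DLT}. Together with Theorem \ref{thm:ME} we obtain
\[
s/2\leq p_{ME}(H,\gr(H))\leq4s^2.
\]
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:OE}]
Take $H$ from Proposition \ref{prop:unimod} with $s=3$, and let $\Gamma$ and $\Lambda$ be $L^{36}$ OE lattices in $H$. We may assume that the actions are ergodic. Let $\beta\colon Y\times\Gamma\to\Lambda$ be the cocycle. Almost every $\beta(y,\cdot)$ is injective. Let $\Phi$ be the automorphism of $\gr(H)$ given by Theorem \ref{thm:cantrell}.

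Inducing $\beta$ with a bounded fundamental domain for $\Gamma$ gives an $L^{36}$ cocycle from $H$ to $H$ over an ergodic action. Its mean extends that of $\beta$, so it is the first layer of $\Phi$. By Theorem \ref{thm:super}(2), $\Phi=\gr\varphi$ for an automorphism $\varphi$ of $H$. Hence $|\det\Phi|=|\det\varphi|=1$.

Let $B\subset\gr\fh$ be a compact box, and let $B'$ be a convex bounded neighbourhood of $\Phi(B)$. By Theorem \ref{thm:cantrell} and compactness of $B$, the expected proportion of the $\gamma\in\Gamma\cap\delta_nB$ with $\beta(y,\gamma)\in\delta_nB'$ tends to one. By injectivity,
\[
(1-o(1))\,\#(\Gamma\cap\delta_nB)\leq\#(\Lambda\cap\delta_nB').
\]
The number of lattice points in these dilates is asymptotic to their volume divided by the covolume. Letting $n\to\infty$ and shrinking $B'$ to $\Phi(B)$ gives $\operatorname{covol}(\Lambda)\leq\operatorname{covol}(\Gamma)$. Equality follows by symmetry. Finally, a group is $L^\infty$ ME to each of its subgroups of finite index.
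\end{proof}

\section{Questions}\label{sec:questions}

The first two parts of Problem \ref{prob} remain open for groups which are not deep. Our argument uses a gap between the degrees of the relations of $\gr\fh$, that is between the weights of its second homology.

\begin{question}
Can gaps between the weights in higher homology replace extendability? In particular, does Theorem \ref{thm:ME} hold when $\gr\fh$ is quadratically presented?
\end{question}

The finite dimensional subrepresentation of Section \ref{sec:induction} already exists for $p\geq2s$. The quadratic exponent comes only from the moments of the map $b$ in Proposition \ref{prop:straight}.

\begin{question}
Does Theorem \ref{thm:ME} hold with an exponent linear in $s$?
\end{question}

The obstruction in Theorem \ref{thm:OE} is the covolume, which has no counterpart for connected groups.

\begin{question}
Is $p_{ME}(G,H)=p_{OE}(G,H)$ for simply connected nilpotent Lie groups?
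\end{question}

\end{document}
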